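\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\supp}{\operatorname{supp}}
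\newcommand{\ob}{\operatorname{ob}}
\newcommand{\tob}{\operatorname{\widetilde{ob}}}
\newcommand{\hA}{\hat{A}}
\newcommand{\halpha}{\hat{\alpha}}

\title{Second cohomology vanishing for cocycle actions on properly infinite C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide when a cocycle action of a countable exact group on a unital properly infinite
C$^*$-algebra is equivalent to a genuine action. This happens if and only if the class of the unit
lifts to equivariant $KK$-theory, and if and only if an associated space of projections receives an
equivariant map from the classifying space for proper actions. The cocycle action need not be outer or
amenable, and the algebra need not be simple, nuclear or $\cO_\infty$-absorbing. Together with examples
of Suzuki, this shows that a countable group is exact if and only if all of its cocycle actions on the
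Cuntz algebra $\cO_2$ are equivalent to genuine actions.
\end{abstract}

\section{Introduction}

A cocycle action $(\alpha,u)$ of a group $G$ on an operator algebra is an action up to inner
automorphisms, which are implemented by a unitary 2-cocycle $u$. The second cohomology vanishing
problem asks when an inner perturbation of $\alpha$ removes $u$. For properly infinite von Neumann
algebras this is always possible, by a theorem of Sutherland \cite{Su80}. For II$_1$ factors the answer
depends on the group. Outer cocycle actions of amenable groups can be untwisted by the work of Ocneanu
\cite{O85} and Popa \cite{P21}, while Connes and Jones \cite{CJ85} found counterexamples for infinite
groups with property (T).

Sutherland's argument uses the fact that a properly infinite von Neumann algebra absorbs
$B(\ell^2(G))$, and this has no counterpart for unital C$^*$-algebras. There are topological
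obstructions too, and the C$^*$-algebra problem is to identify all of them. Izumi and Matui solved it
for outer cocycle actions on Kirchberg algebras, first for $\Z^2$ \cite[Theorem 7.11]{IM10} and then
for poly-$\Z$ groups \cite{IMI}, \cite{IMII}. Their criterion \cite[Theorem 3.8]{IMII} is the existence
of a homotopy fixed point in a space of projections. It is proved by induction on the Hirsch length,
for cocycle actions with an approximately central equivariant copy of $\cO_\infty$.

For more general groups, the available results come from the classification theory of Gabe and Szab\'o
\cite{GS24}. Their existence theorem realizes $KK^G$-classes by cocycle morphisms when the target is an
amenable outer action on a Kirchberg algebra. Their $\cO_2$-embedding theorem implies that an outer
cocycle action of an exact group on a unital Kirchberg algebra can be untwisted after tensoring with
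the trivial action on $\cO_2$. In the opposite direction, Suzuki \cite[Theorem 5.4]{S24} showed that
every non-exact group has a cocycle action on $\cO_2$ that cannot be untwisted even after tensoring,
and he remarked that no such example exists for exact groups. These results leave open whether a given
cocycle action of a non-amenable group can be untwisted as it stands, even on $\cO_2$.

The purpose of this paper is to solve the vanishing problem for all exact groups and all unital
properly infinite C$^*$-algebras. In Theorem \ref{main} we show that a cocycle action is equivalent to
a genuine action exactly when the class of the unit lifts to equivariant $KK$-theory, and that the
Izumi--Matui criterion holds in the same generality. In particular, there is no obstruction if the
algebra contains $\cO_2$ unitally (Theorem \ref{standard}), which is a C$^*$-algebra version of
Sutherland's theorem. Thus the groups with the vanishing property for $\cO_2$ are precisely the exact
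groups (Corollary \ref{exactness}). For groups of small cohomological dimension the obstruction reduces
to a single cohomology class (Corollaries \ref{cd2} and \ref{cd4}). For example, there are infinite
property (T) groups all of whose cocycle actions on the Cuntz algebras can be untwisted.

Our proof needs no Rohlin type property and no central sequences. Exactness allows us to compress the
regular Hilbert module, almost equivariantly, into a finitely generated submodule. The compression is
not adjointable, but it still produces almost invariant projections that dominate all the others.
Cuntz's comparison theorem then provides both the existence and the uniqueness statements needed for an
intertwining argument.

\section{Preliminaries}

In this paper $G$ is a countable discrete group with neutral element $e$, and $A$ is a non-zero unital
properly infinite C$^*$-algebra, that is, $A$ contains two isometries with orthogonal ranges. We do not
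assume that $A$ is separable. We write $U(A)$ for its unitary group and $U(A)_0$ for the connected
component of $1$. Tensor products are minimal. We put $\K=\K(\ell^2(\N))$. The matrix units of $\K$ and
of $\K(\ell^2(G))$ are denoted by $E_{i,j}$ and $E_{g,h}$, and $\lambda$ is the left regular
representation. For a $\sigma$-unital $G$-C$^*$-algebra $B$, the map forgetting the action is denoted by
$$\res:KK^G(\C,B)\to K_0(B).$$

A cocycle action $(\alpha,u)$ of $G$ on $A$ consists of $\alpha_g\in\Aut(A)$ and $u(g,h)\in U(A)$ with
$$\alpha_g\circ\alpha_h=\Ad u(g,h)\circ\alpha_{gh},\qquad \alpha_g(u(h,k))u(g,hk)=u(g,h)u(gh,k).$$
It is \textit{equivalent to a genuine action} if there are $v_g\in U(A)$ with
\begin{equation}\label{untwist}
v_g\alpha_g(v_h)u(g,h)=v_{gh}.
\end{equation}

Let $\hA=A\otimes\K(\ell^2(G))$ and $p_A=1\otimes E_{e,e}$. By a \textit{stabilization} of $(\alpha,u)$
we mean an action $\halpha_g=\Ad Z_g\circ(\alpha_g\otimes\id)$ on $\hA$, where the $Z_g\in M(\hA)$ are
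unitaries with
\begin{equation}\label{stab}
Z_g(\alpha_g\otimes\id)(Z_h)(u(g,h)\otimes1)=Z_{gh}.
\end{equation}
Stabilizations always exist (see \cite{PR89}). The \textit{standard} one is given by
$Z_g=\sum_k u(g,k)^*\otimes E_{gk,k}$, and it satisfies
\begin{equation}\label{std}
\halpha_s(a\otimes E_{g,h})=u(s,g)^*\alpha_s(a)u(s,h)\otimes E_{sg,sh}.
\end{equation}

\begin{definition}
A projection $q$ in a $G$-C$^*$-algebra $(B,\beta)$ is \textit{cocycle invariant} if there are
$w_g\in B$ with
$$w_gw_g^*=q,\qquad w_g^*w_g=\beta_g(q),\qquad w_g\beta_g(w_h)=w_{gh}.$$
\end{definition}

\begin{lemma}\label{translation}
Let $\halpha$ be any stabilization of $(\alpha,u)$. Then $(\alpha,u)$ is equivalent to a genuine action
if and only if $p_A$ is cocycle invariant in $(\hA,\halpha)$.
\end{lemma}

\begin{proof}
The partial isometries with final projection $p_A$ and initial projection
$\halpha_g(p_A)=Z_gp_AZ_g^*$ are exactly the elements $w_g=(v_g\otimes E_{e,e})Z_g^*$ with
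$v_g\in U(A)$. For these, Eq.(\ref{stab}) gives
$$w_g\halpha_g(w_h)=(v_g\alpha_g(v_h)u(g,h)\otimes E_{e,e})Z_{gh}^*,$$
and this equals $w_{gh}$ if and only if Eq.(\ref{untwist}) holds.
\end{proof}

We now recall three known theorems. The first is due to Cuntz \cite{C81} (see
\cite[Proposition 4.1.4]{R02}).

\begin{theorem}[Cuntz]\label{Cuntz}
Let $D$ be a C$^*$-algebra containing a full properly infinite projection. Then every element of
$K_0(D)$ is the class of such a projection in $D$, and two such projections with the same class are
Murray--von Neumann equivalent.
\end{theorem}

The second is the description of exactness as property A (see \cite{Oz00}, \cite[Theorem 5.1.6]{BO08}).

\begin{theorem}[Ozawa]\label{Ozawa}
The group $G$ is exact if and only if, for every finite $S\subset G$ and $\varepsilon>0$, there are a
finite $F\subset G$ and unit vectors $\zeta_g\in\ell^2(G)$ such that $\supp\zeta_g\subset Fg$ and
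$\|\zeta_{sg}-\zeta_g\|\leq\varepsilon$ for all $g\in G$ and $s\in S$.
\end{theorem}

We fix a second countable locally compact model $X$ of the classifying space $\underline{E}G$ for
proper actions (see \cite[Section 4]{KS03}). It is contractible. If $G$ is torsion-free, then
$X\to X/G$ is a principal $G$-bundle, and so $X$ maps equivariantly to every model of $EG$. We also fix
a cut-off function $c:X\to[0,1]$. Thus the continuous functions $c_g(x)=c(g^{-1}x)$ have locally finite
supports, and $\sum_gc_g^2=1$.

Exact groups embed coarsely into Hilbert space (see \cite[Section 5.5]{BO08}), and hence they have a
$\gamma$-element by \cite{T05}. We need only the following part of this statement.

\begin{theorem}[Tu]\label{Tu}
If $G$ is exact, there exist a separable, possibly graded, $G$-$C_0(X)$-algebra $P$ and classes
$\eta\in KK^G(\C,P)$ and $d\in KK^G(P,\C)$ such that $\res(\eta\otimes_Pd)=1$.
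\end{theorem}

Finally, every $\sigma$-unital $G$-C$^*$-algebra $(B,\beta)$ has an approximate unit $(e_n)$ of
positive contractions with $\|\beta_g(e_n)-e_n\|\to0$ for all $g\in G$ (see \cite[Lemma 1.4]{K88}). We
call such an approximate unit asymptotically invariant.

\section{Almost invariant projections}

In this section $G$ is exact, and $\beta$ is an arbitrary action of $G$ on $B=A\otimes\K(H)$, where $H$
is a non-zero separable Hilbert space. We set
$$C=B\otimes\K\otimes\K(\ell^2(G)),\qquad \sigma_g=\beta_g\otimes\id\otimes\Ad\lambda_g.$$
Note that $C\cong A\otimes\K$. We identify $K_0(B)$ with $K_0(C)$ by means of the corner embedding
$b\mapsto b\otimes E_{1,1}\otimes E_{e,e}$. A projection $q\in B$ is cocycle invariant if and only if
its image in $C$ is, because the relevant partial isometries in $C$ are necessarily of the form
$w_g\otimes E_{1,1}\otimes E_{e,g}$.

\subsection{Isometric left multipliers}

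An \textit{isometric left multiplier} of a C$^*$-algebra $D$ is an element $V\in D^{**}$ with $V^*V=1$
and $VD\subset D$. We do not require $V^*D\subset D$.

\begin{lemma}\label{multipliers}
Let $q$ be a full properly infinite projection in $D=A\otimes\K$. Then there is a sequence of isometric
left multipliers $t_k$ of $D$ with $qt_k=t_k$, and with $t_k^*t_l=0$ for $k\neq l$.
\end{lemma}

\begin{proof}
The projection $q$ dominates infinitely many mutually orthogonal copies of itself, and every projection
in $D$ is subequivalent to $q$. Hence there are partial isometries $s_{k,j}\in qD$, for $k,j\in\N$,
with mutually orthogonal ranges and $s_{k,j}^*s_{k,j}=1\otimes E_{j,j}$. Let $t_k=\sum_js_{k,j}$, which
converges strongly in $D^{**}$. The $t_k$ are isometries with mutually orthogonal ranges under $q$.
Since $t_k(1\otimes E_{j,j})=s_{k,j}\in D$ for every $j$, we have $t_kD\subset D$.
\end{proof}

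The next lemma is where exactness and proper infiniteness are combined.

\begin{lemma}\label{compression}
For every finite $S\subset G$ and $\varepsilon>0$, there are an isometric left multiplier $V$ of $C$
and a projection $f\in C$ such that $fV=V$ and $\|\sigma_s(V)-V\|\leq\varepsilon$ for all $s\in S$.
\end{lemma}

\begin{proof}
Let $D=B\otimes\K$ and $\theta=\beta\otimes\id$, so that $C^{**}=D^{**}\bar\otimes B(\ell^2(G))$. We
take $q\in D$ and isometric left multipliers $t_k$ as in Lemma \ref{multipliers}, now indexed by
$k\in G$.

Let $\xi=(\xi_g)_{g\in G}$ be a bounded family of finitely supported vectors in $\ell^2(G)$, and put
$$V_g(\xi)=\sum_{h\in G}\xi_g(h)\,\theta_h(t_{h^{-1}g})\otimes E_{h,g}.$$
For a fixed $h$, the isometries $\theta_h(t_{h^{-1}g})$, $g\in G$, have mutually orthogonal ranges.
Therefore $V_g(\xi)^*V_{g'}(\xi)=0$ for $g\neq g'$, and
$V_g(\xi)^*V_g(\xi)=\|\xi_g\|^2\,1\otimes E_{g,g}$. It follows that $V(\xi)=\sum_gV_g(\xi)$ converges
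strongly, depends linearly on $\xi$, and satisfies
\begin{equation}\label{norm}
V(\xi)^*V(\xi)=\sum_{g\in G}\|\xi_g\|^2\,1\otimes E_{g,g}.
\end{equation}
For $a\in D$, the product $V(\xi)(a\otimes E_{g,g'})$ is a finite sum of elements of $C$, and so
$V(\xi)C\subset C$. Since $(sh)^{-1}(sg)=h^{-1}g$, we also have
$$\sigma_s(V(\xi))=V(\xi^s),\qquad\text{where}\quad \xi^s_g(h)=\xi_{s^{-1}g}(s^{-1}h).$$

Now we take $F$ and $\zeta_g$ as in Theorem \ref{Ozawa}, and set $\xi_g(h)=\zeta_g(h^{-1}g)$. Each
$\xi_g$ is a unit vector supported in $F^{-1}$. Thus $V=V(\xi)$ is an isometric left multiplier, and
$fV=V$ for
$$f=\sum_{h\in F^{-1}}\theta_h(q)\otimes E_{h,h}\in C.$$
We have $\xi^s_g(h)=\zeta_{s^{-1}g}(h^{-1}g)$, and Eq.(\ref{norm}) applied to $\xi^s-\xi$ gives
$$\|\sigma_s(V)-V\|=\sup_{g\in G}\|\zeta_{s^{-1}g}-\zeta_g\|\leq\varepsilon$$
for $s\in S$.
\end{proof}

\subsection{Large projections}

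For a $G$-C$^*$-algebra $D$, we let $G$ act termwise on $D^\infty=\ell^\infty(\N,D)/c_0(\N,D)$, and we
regard $D$ as the subalgebra of constant sequences. We have equivariant inclusions
$C^\infty\subset M(C)^\infty\subset(C^{**})^\infty$. The algebra we are interested in is the fixed
point algebra
$$\cC=(C^\infty)^G.$$
A \textit{reindexing} is a map $\nu:\N\to\N$ with $\nu(n)\to\infty$. It induces an equivariant
endomorphism $\nu^*:(x_n)\mapsto(x_{\nu(n)})$ of each of these algebras.

Let $\cV$ be the set of $G$-invariant elements of $(C^{**})^\infty$ that are represented by sequences
of isometric left multipliers of $C$. Every $V\in\cV$ is an isometry with $VC^\infty\subset C^\infty$
and $V\cC\subset\cC$. We fix two isometries $r_1,r_2\in1\otimes M(\K)\otimes1\subset M(C)$ with
orthogonal ranges. They are $G$-invariant. If $V\in\cV$, then $Vr_i$, $r_iV$ and $\nu^*(V)$ belong to
$\cV$.

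\begin{definition}
A projection $p\in\cC$ is \textit{large} if $pV=V$ for some $V\in\cV$.
\end{definition}

\begin{lemma}\label{large}
\begin{itemize}
\item[$(1)$] A large projection $p$ is full and properly infinite, both in $\cC$ and in $C^\infty$. For
every reindexing $\nu$, the projection $\nu^*(p)$ is large.
\item[$(2)$] Every element of $K_0(\cC)$ is the class of a large projection.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $pV=V$ with $V\in\cV$. If $x$ is in $\cC$ or in $C^\infty$, then $Vx$ is in the same algebra
and $x^*x=(Vx)^*p(Vx)$. Hence $p$ is full. The elements $Vr_1p$ and $Vr_2p$ of $\cC$ are partial
isometries with initial projection $p$, and their ranges are orthogonal and lie under $p$. Hence $p$ is
properly infinite. The last statement follows from $\nu^*(p)\nu^*(V)=\nu^*(V)$.

(2) We first treat the zero class. Applying Lemma \ref{compression} to finite sets increasing to $G$
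and to $\varepsilon=1/n$, we get $V=(V_n)\in\cV$ and projections $f_n\in C$ with $f_nV_n=V_n$. We
choose a subsequence $(h_n)$ of an asymptotically invariant approximate unit of $C$ such that
$\|h_nf_n-f_n\|\to0$. It defines a positive contraction $h\in\cC$ with $hV=V$, and hence with
$(1-h)^{1/2}V=0$.

Following the use of scaling elements by Blackadar and Cuntz \cite{BC82}, we set
$$s=Vr_1h^{1/2}+(1-h)^{1/2}\in1+\cC.$$
The cross terms in $s^*s$ vanish, and so $s^*s=h+(1-h)=1$. Thus $p=1-ss^*$ is a projection in $\cC$
with $[p]_0=0$. Moreover
$$s^*Vr_2=h^{1/2}r_1^*r_2+(1-h)^{1/2}Vr_2=0.$$
This shows $pVr_2=Vr_2$, and $p$ is large.

Now let $y\in K_0(\cC)$. By (1) and Theorem \ref{Cuntz}, there is a projection $p'\in\cC$ with
$[p']_0=y$. The projection $r_1p'r_1^*+r_2pr_2^*$ has class $y$ too. It is large, because it fixes
$r_2Vr_2\in\cV$ under left multiplication.
\end{proof}

\subsection{From sequences to cocycles}

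We use two standard lifting facts. A projection in $C^\infty$ is represented by a sequence of
projections. If $(p_n)$ and $(q_n)$ are sequences of projections representing $v^*v$ and $vv^*$ for
some $v\in C^\infty$, then $v$ has a representative $(v_n)$ with $v_n^*v_n=p_n$ and $v_nv_n^*=q_n$ for
all large $n$. Indeed, we may take the polar part of $q_nx_np_n$ for any representative $(x_n)$ of $v$.

The idea of descending from a sequence algebra by means of invariance under reindexing is taken from
Gabe \cite{G20}.

\begin{proposition}\label{descent}
Let $q\in C$ be a full properly infinite projection. Assume that there is $y\in K_0(\cC)$ which is
fixed by $K_0(\nu^*)$ for every reindexing $\nu$, and whose image in $K_0(C^\infty)$ is $[q]_0$. Then
$q$ is cocycle invariant.
\end{proposition}

\begin{proof}
Let $p$ be a large projection with $[p]_0=y$, represented by projections $p_n\in C$. By Lemma
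\ref{multipliers} there is an isometric left multiplier $t$ of $C$ with $qt=t$. Since
$x^*x=(tx)^*q(tx)$ for $x\in C^\infty$, the projection $q$ is full in $C^\infty$. Theorem \ref{Cuntz}
shows that $p$ and $q$ are equivalent in $C^\infty$, and so $p_n$ is equivalent to $q$ for all large
$n$.

We claim that for every finite $S\subset G$ and $\varepsilon>0$ there is $N$ with the following
property: for all $m,n\geq N$, there is $v\in C$ with
$$v^*v=p_m,\qquad vv^*=p_n,\qquad \max_{s\in S}\|\sigma_s(v)-v\|<\varepsilon.$$
If the claim fails, there are reindexings $\nu_1$ and $\nu_2$ such that no pair
$(m,n)=(\nu_1(j),\nu_2(j))$ admits such an element $v$. However, $\nu_1^*(p)$ and $\nu_2^*(p)$ are
large projections of the same class $y$. They are therefore equivalent in $\cC$ by Lemma \ref{large}
and Theorem \ref{Cuntz}. Lifting a partial isometry between them, we obtain the required element for
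every large $j$, which is a contradiction.

Let $S_j$ be finite sets increasing to $G$. By the claim, there are $n_1<n_2<\cdots$ and $v_j\in C$
such that $p_{n_1}$ is equivalent to $q$ and
$$v_j^*v_j=p_{n_j},\qquad v_jv_j^*=p_{n_{j+1}},\qquad \max_{s\in S_j}\|\sigma_s(v_j)-v_j\|<2^{-j}.$$
We choose $z_1\in C$ with $z_1^*z_1=q$ and $z_1z_1^*=p_{n_1}$, and put $z_{j+1}=v_jz_j$. Then
$z_j^*z_j=q$ and $z_jz_j^*=p_{n_j}$. The elements $w_{g,j}=z_j^*\sigma_g(z_j)$ satisfy
$$w_{g,j+1}-w_{g,j}=z_j^*v_j^*(\sigma_g(v_j)-v_j)\sigma_g(z_j),$$
and so they converge in norm to some $w_g\in C$. We have
\begin{gather*}
w_{g,j}w_{g,j}^*=z_j^*\sigma_g(p_{n_j})z_j,\qquad
w_{g,j}^*w_{g,j}=\sigma_g(z_j)^*p_{n_j}\sigma_g(z_j),\\
w_{g,j}\sigma_g(w_{h,j})=z_j^*\sigma_g(p_{n_j})\sigma_{gh}(z_j).
\end{gather*}
Since $\|\sigma_g(p_{n_j})-p_{n_j}\|\to0$, passing to the limit gives $w_gw_g^*=q$,
$w_g^*w_g=\sigma_g(q)$ and $w_g\sigma_g(w_h)=w_{gh}$.
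\end{proof}

\section{Vanishing theorems}

\subsection{Algebras containing $\cO_2$}

Our first theorem needs no $KK$-theory.

\begin{theorem}\label{standard}
Every cocycle action of a countable exact group on a unital C$^*$-algebra containing $\cO_2$ unitally
is equivalent to a genuine action.
\end{theorem}

\begin{proof}
Such an algebra $A$ is properly infinite and has $[1_A]_0=0$. Let $(B,\beta)$ be a stabilization of the
cocycle action. Proposition \ref{descent} with $y=0$ shows that $p_A$ is cocycle invariant, and Lemma
\ref{translation} applies.
\end{proof}

Recall that a $G$-kernel on a simple unital C$^*$-algebra $A$ is an injective homomorphism
$\alpha:G\to\Out(A)$. Its obstruction $\ob(\alpha)\in H^3(G,\T)$ vanishes exactly when $\alpha$ is
induced by a cocycle action.

\begin{cor}\label{exactness}
The following conditions are equivalent for a countable group $G$.
\begin{itemize}
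\item[$(1)$] $G$ is exact.
\item[$(2)$] Every cocycle action of $G$ on $\cO_2$ is equivalent to a genuine action.
\item[$(3)$] Every $G$-kernel on $\cO_2$ with trivial obstruction lifts to a homomorphism
$G\to\Aut(\cO_2)$.
\end{itemize}
\end{cor}

\begin{proof}
Theorem \ref{standard} shows that (1) implies (2), and (2) clearly implies (3).

Assume that $G$ is not exact. By \cite[Theorem 5.4]{S24}, there is a cocycle action $(\alpha,u)$ on
$\cO_2$ whose tensor product with a cocycle action on a separable unital C$^*$-algebra is never
equivalent to a genuine action. Let $\beta$ be an outer action of $G$ on $\cO_\infty$, for instance the
quasi-free action associated with $\lambda$. Then $\alpha\otimes\beta$ defines a $G$-kernel on
$\cO_2\otimes\cO_\infty\cong\cO_2$ with trivial obstruction. If it lifted to an action, then
$(\alpha\otimes\beta,u\otimes\mu)$ would be equivalent to a genuine action for some $\mu\in Z^2(G,\T)$,
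because the center of the algebra is trivial. This contradicts the choice of $(\alpha,u)$.
\end{proof}

\subsection{The complete obstruction}

In this subsection $G$ is exact, and we keep the notation $(B,\beta)$, $(C,\sigma)$ and $\cC$ of the
previous section. Let $Q=M(C)/C$. The next lemma combines the $\gamma$-element with the equivariant
stabilization argument of Mingo and Phillips \cite{MP84}.

\begin{lemma}\label{Fredholm}
For every $x\in KK^G(\C,B)$, there is a unitary $T\in Q^G$ whose class is sent to $\res(x)$ by the
index map $K_1(Q)\to K_0(C)$.
\end{lemma}

\begin{proof}
Let $P$, $\eta$ and $d$ be as in Theorem \ref{Tu}, and let $x'=\eta\otimes_P(d\otimes_\C x)$. Then
$\res(x')=\res(x)$. We represent $\eta$ on a module $E_1$ on which $\C$ acts unitally, and
$d\otimes_\C x$ on a module $E_2$. Then $x'$ is represented by a Kasparov cycle $(E,F)$ with
$E=E_1\hat\otimes_PE_2$. Since $C_0(X)$ maps into the center of $M(P)$, it acts on $E_1$ by even
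adjointable operators, non-degenerately and equivariantly. Hence it acts in the same way on the even
and odd parts $E^\pm$ of $E$.

Let $\cH=\ell^2(G)\otimes\ell^2(\N)\otimes B$, with the action $\lambda\otimes1\otimes\beta$. The
algebra of compact operators on $\cH$ is $(C,\sigma)$. The map
$$E^\pm\ni\xi\mapsto\sum_{g\in G}\delta_g\otimes c_g\xi\in\ell^2(G)\otimes E^\pm$$
is an equivariant adjointable isometry, because $\sum_gc_g^2$ converges strictly to $1$. By Kasparov's
stabilization theorem there is an adjointable isometry $J:E^\pm\to\ell^2(\N)\otimes B$. The direct sum
$\bigoplus_gg(J)$ of its translates is an equivariant adjointable isometry from
$\ell^2(G)\otimes E^\pm$ to $\cH$. Thus $E^\pm$ is an equivariant direct summand of $\cH$. Since $\cH$
is equivariantly isomorphic to the direct sum of countably many copies of itself, the Eilenberg swindle
gives equivariant unitaries $E^\pm\oplus\cH\cong\cH$.

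After adding a degenerate cycle, we may therefore assume $E^+=E^-=\cH$. The two off-diagonal corners of
$F$ are then elements of $M(C)$ whose images in $Q$ are $G$-invariant unitaries. Their indices are
$\pm\res(x')$, and we let $T$ be the one with the correct sign.
\end{proof}

\begin{theorem}\label{projections}
Let $\beta$ be an action of a countable exact group $G$ on $B=A\otimes\K(H)$. A full properly infinite
projection $q\in B$ is cocycle invariant if and only if $[q]_0$ is in the image of
$\res:KK^G(\C,B)\to K_0(B)$.
\end{theorem}

\begin{proof}
If $q$ is cocycle invariant, the maps $\xi\mapsto w_g\beta_g(\xi)$ make $qB$ an equivariant Hilbert
$B$-module. The cycle $(qB,0)$ is then a lift of $[q]_0$.

Conversely, let $[q]_0=\res(x)$, and take $T$ as in Lemma \ref{Fredholm}. Let
$\cE=M(C)+C^\infty\subset M(C)^\infty$. Since $M(C)\cap C^\infty=C$, we have an extension
\begin{equation}\label{ext1}
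0\to C^\infty\to\cE\to Q\to0.
\end{equation}
We claim that the sequence of fixed point algebras
\begin{equation}\label{ext2}
0\to\cC\to\cE^G\to Q^G\to0
\end{equation}
is exact too. Only surjectivity needs a proof. Let $m\in M(C)$ satisfy $\sigma_g(m)-m\in C$ for all
$g$, and let $(e_n)$ be an asymptotically invariant approximate unit of $C$. Then
$$\sigma_g((1-e_n)m)-(1-e_n)m=(e_n-\sigma_g(e_n))\sigma_g(m)+(1-e_n)(\sigma_g(m)-m)$$
tends to $0$. Hence $((1-e_n)m)_n$ is an element of $\cE^G$ lifting $m+C$.

Let $y\in K_0(\cC)$ be the index of $T$ for the extension (\ref{ext2}). Every $\nu^*$ is an
endomorphism of this extension that induces the identity on $Q^G$. By naturality of the index map, $y$
is fixed by $K_0(\nu^*)$. Both the extension (\ref{ext2}) and the extension $0\to C\to M(C)\to Q\to0$
are contained in the extension (\ref{ext1}). Using naturality again, we see that $y$ and $[q]_0$ have
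the same image in $K_0(C^\infty)$. Now Proposition \ref{descent} finishes the proof.
\end{proof}

To pass from topology to $KK^G$, we use the Dirac-dual Dirac method of Kasparov \cite{K88}. Techniques
of this kind were brought to group actions on Kirchberg algebras by Meyer \cite{M21}.

\begin{lemma}\label{dualDirac}
Let $p:X\to B$ be a continuous equivariant map whose values are projections, and let $x_0\in X$. Then
$[p(x_0)]_0$ is in the image of $\res$.
\end{lemma}

\begin{proof}
The non-degenerate homomorphism $C_0(X)\otimes B\to M(P\otimes B)$ sends the multiplier $p$ to an even
invariant projection $\tilde p$ commuting with $P\otimes1$. We have $P=C_0(X)P$, and
$fp\in C_0(X)\otimes B$ for $f\in C_0(X)$. Hence $\varphi(a)=(a\otimes1)\tilde p$ defines an
equivariant homomorphism $\varphi:P\to P\otimes B$. A contraction of $X$ to $x_0$ gives a
non-equivariant homotopy from $\varphi$ to the map $a\mapsto a\otimes p(x_0)$. Therefore $\res$ sends
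$$\eta\otimes_P[\varphi]\otimes_{P\otimes B}(d\otimes\id_B)\in KK^G(\C,B)$$
to $\res(\eta\otimes_Pd)[p(x_0)]_0=[p(x_0)]_0$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $(\alpha,u)$ be a cocycle action of a countable exact group $G$ on a unital properly infinite
C$^*$-algebra $A$, and let $(\hA,\halpha)$ be its standard stabilization. The following conditions are
equivalent.
\begin{itemize}
\item[$(1)$] $(\alpha,u)$ is equivalent to a genuine action.
\item[$(2)$] There is a continuous equivariant map from $\underline{E}G$ to the space of projections in
$\hA$ of class $[p_A]_0$.
\item[$(3)$] $[p_A]_0$ is in the image of $\res:KK^G(\C,\hA)\to K_0(\hA)$.
\end{itemize}
The implications from $(2)$ to $(3)$ and from $(3)$ to $(1)$ hold for every stabilization.
\end{theorem}

\begin{proof}
Lemma \ref{dualDirac} shows that (2) implies (3). Theorem \ref{projections} and Lemma \ref{translation}
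show that (3) implies (1). These arguments apply to any stabilization.

Assume (1), and take $v_g$ as in Eq.(\ref{untwist}) (cf.\ \cite[Lemma 3.9]{IMII}). For $x\in X$, let
$z(x)=\sum_hc_h(x)v_h\otimes E_{e,h}$. Then $z$ is continuous and $z(x)z(x)^*=p_A$. Hence
$$p(x)=z(x)^*z(x)=\sum_{g,h\in G}c_g(x)c_h(x)\,v_g^*v_h\otimes E_{g,h}$$
is a projection equivalent to $p_A$. Eq.(\ref{untwist}) gives $\alpha_s(v_h)u(s,h)=v_s^*v_{sh}$, and so
Eq.(\ref{std}) yields
$$\halpha_s(v_g^*v_h\otimes E_{g,h})=v_{sg}^*v_{sh}\otimes E_{sg,sh}.$$
Since $c_{sg}(sx)=c_g(x)$, we get $\halpha_s(p(x))=p(sx)$, which is (2).
\end{proof}

\subsection{Groups of small dimension}

For torsion-free $G$, condition (2) asks for a section of a fiber bundle over $BG$, and so obstruction
theory applies. The following corollary extends \cite[Theorem 7.11]{IM10}, which concerns outer cocycle
actions of $\Z^2$ on Kirchberg algebras.

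\begin{cor}\label{cd2}
Let $G$ be an exact group of cohomological dimension at most $2$, and let $(\alpha,u)$ be a cocycle
action of $G$ on $A$. If all $u(g,h)$ belong to $U(A)_0$, then $(\alpha,u)$ is equivalent to a genuine
action. In particular, if $A$ is purely infinite and simple, then $(\alpha,u)$ is equivalent to a
genuine action if and only if the class of $[u(\cdot,\cdot)]_1$ in $H^2(G,K_1(A))$ is zero.
\end{cor}

\begin{proof}
The group $G$ is torsion-free, and we may assume that it is infinite. Let
$W=\{z\in\hA;\;z^*z=p_A\}$, let $\pi(z)=zz^*$, and let $Y=\pi(W)$. The space $W$ is contractible.
Indeed, take a strongly continuous path of isometries $R_t$ on $\ell^2(G)$ with $R_0=1$ and
$R_1^*\delta_e=0$. We first deform $z$ to $(1\otimes R_1)z$, and then rotate it to $p_A$.

The maps $U_g(z)=Z_g(\alpha_g\otimes\id)(z)$ preserve $W$, and they satisfy
$$\pi\circ U_g=\halpha_g\circ\pi,\qquad U_g(U_h(z))=U_{gh}(z)(u(g,h)^*\otimes1).$$
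We use the model of $EG$ whose $n$-simplices are the elements of $G^{n+1}$. For each $h\in G$ we choose
a path $\omega_h$ in $W$ from $p_A$ to $U_h(p_A)$. Sending the edge $(g,gh)$ to
$\halpha_g\circ\pi\circ\omega_h$, we get an equivariant map from the 1-skeleton of $EG$ to $Y$.

The concatenation of $\omega_g$ and $U_g\circ\omega_h$ ends at $U_{gh}(p_A)(u(g,h)^*\otimes1)$. Since
$u(g,h)\in U(A)_0$, this point is joined to the endpoint of $\omega_{gh}$ within a fiber of $\pi$.
Thus, up to reparametrization, the image of the boundary of $(e,g,gh)$ lifts to a loop in $W$, and it
is null-homotopic. Our map therefore extends equivariantly to the 2-skeleton. The remaining
obstructions lie in the groups $H^{n+1}(BG,\pi_n(Y))$ with local coefficients, for $n\geq2$ (see
\cite[Chapter VI]{W78}). They all vanish, and Theorem \ref{main} gives the first statement.

If $A$ is purely infinite and simple, then $U(A)/U(A)_0=K_1(A)$ by \cite{C81}. The class in
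$H^2(G,K_1(A))$ is then zero exactly when an inner perturbation moves all $u(g,h)$ into $U(A)_0$. This
gives the second statement.
\end{proof}

Now let $A$ be a strongly self-absorbing Kirchberg algebra with $K_1(A)=0$, for example $\cO_\infty$.
For a cocycle action $(\alpha,u)$, we choose paths $\tilde u(g,h)$ in $U(A)$ from $1$ to $u(g,h)$. The
loops
\begin{equation}\label{loops}
\alpha_g(\tilde u(h,k))\,\tilde u(g,hk)\,\tilde u(gh,k)^{-1}\tilde u(g,h)^{-1}
\end{equation}
form a 3-cocycle with values in $\pi_1(U(A))=K_0(A)$. Its class is the invariant
$\kappa^3(\alpha,u)\in H^3(G,K_0(A))$ of \cite[Section 8.1]{IMI}, which is unchanged by inner
perturbations. For a lifting of a $G$-kernel $\alpha$, the formula (\ref{loops}) gives paths from $1$
to $\T$. The homotopy classes of such paths form an extension
\begin{equation}\label{sharp}
0\to K_0(A)\to K_0^\#(A)\to\T\to0,
\end{equation}
and we obtain Izumi's invariant $\tob(\alpha)\in H^3(G,K_0^\#(A))$ \cite[Section 3.2]{I23}. Its image
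in $H^3(G,\T)$ is $\ob(\alpha)$.

\begin{cor}\label{cd4}
Let $A$ be as above, and let $G$ be a torsion-free exact group with $H^{2k+1}(G,K_0(A))=0$ for all
$k\geq2$. For example, $G$ may be any exact group of cohomological dimension at most $4$.
\begin{itemize}
\item[$(1)$] A cocycle action $(\alpha,u)$ of $G$ on $A$ is equivalent to a genuine action if and only
if $\kappa^3(\alpha,u)=0$.
\item[$(2)$] A $G$-kernel $\alpha$ on $A$ lifts to an action if and only if $\tob(\alpha)=0$.
\end{itemize}
\end{cor}

\begin{proof}
Both invariants vanish for genuine actions. For the converses we may assume that $G$ is infinite.

(1) Let $\Aut_0(\hA)$ be the connected component of the identity in $\Aut(\hA)$. By
\cite[Theorem 4.2]{I23}, for a suitable stabilization $\halpha$, the class $\kappa^3(\alpha,u)$ is the
primary obstruction to a section of the bundle $(EG\times\Aut_0(\hA))/G\to BG$. We have
$\pi_n(\Aut_0(\hA))\cong K_n(A)$ for $n\geq1$ by \cite[Theorem 2.18]{DP16}. The group $G$ acts
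trivially on these groups, since it acts by left translations on a path connected group. Thus the
higher obstructions lie in $H^{2k+1}(G,K_0(A))$ with $k\geq2$. If $\kappa^3(\alpha,u)=0$, there is
therefore a continuous map $\Phi:EG\to\Aut_0(\hA)$ with $\Phi(gx)=\halpha_g\circ\Phi(x)$. We apply
Theorem \ref{main} to the map $x\mapsto\Phi(x)(p_A)$.

(2) If $\tob(\alpha)=0$, then $\ob(\alpha)=0$, and $\alpha$ is induced by a cocycle action
$(\tilde\alpha,u)$. The image of $\kappa^3(\tilde\alpha,u)$ in $H^3(G,K_0^\#(A))$ is $\tob(\alpha)=0$.
Hence $\kappa^3(\tilde\alpha,u)=\partial[\mu]$ for some $\mu\in Z^2(G,\T)$, where $\partial$ is the
connecting map for the extension (\ref{sharp}). Multiplying the paths in (\ref{loops}) by scalar paths
from $1$ to $\mu(g,h)^{-1}$, we get $\kappa^3(\tilde\alpha,\mu^{-1}u)=0$. Now (1) applies.
\end{proof}

\begin{example}
Let $G$ be a torsion-free cocompact lattice in $SL(3,\Q_p)$. It is exact, it has property (T), and it
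acts freely on a contractible 2-dimensional building. By Corollary \ref{cd2}, every cocycle action of
$G$ on $\cO_n$, for $2\leq n\leq\infty$, is equivalent to a genuine action. In contrast, $G$ has a
cocycle action on a II$_1$ factor that cannot be untwisted \cite{CJ85}.
\end{example}

\section{Comments}

1. Neither hypothesis of Theorem \ref{main} can be omitted. For a non-exact group, Suzuki's cocycle
action on $\cO_2$ satisfies (3), because $K_0(\cO_2)=0$, but it does not satisfy (1). For $G=\Z^2$ and
the algebra $\C$, a cohomologically non-trivial scalar cocycle does not satisfy (1). It does satisfy
(2), because the projective space of $\ell^2(G)$ is simply connected. We have no general criterion for
untwisting a given cocycle action of a non-exact group.

2. The literal analogue of Sutherland's theorem, with no condition on $K$-theory, holds only for free
groups. Indeed, write $G=F/N$ with $F$ free, and let $L=N/[N,N]$. Every extension of $G$ by an abelian
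group is a push-out of $F/[N,N]$. If $G$ is not free, the class of this extension in $H^2(G,L)$ is
therefore non-zero by the Stallings--Swan theorem. The extension defines a cocycle action on
$C^*(L)\otimes\cO_\infty$. Since $L$ is an equivariant direct summand of $K_1(C^*(L))$, its class in
$H^2(G,K_1(C^*(L)))$ is non-zero, and it cannot be untwisted.

3. Every action $\beta$ of an exact group on $B=A\otimes\K$ is cocycle conjugate to
$\alpha\otimes\id_\K$ for an action $\alpha$ on a unital corner of $B$. For outer poly-$\Z$ actions on
Kirchberg algebras this was observed in \cite[Section 2]{IMII}. To see it in general, take a full
properly infinite projection $q\in B$ with $[q]_0=0$. By Proposition \ref{descent} it is cocycle
invariant, say with partial isometries $w_g$. Since $q$ is full and $B$ is stable, there are $a_i\in B$
with $a_i^*a_i=q$ and $\sum_ia_ia_i^*=1$ strictly (see \cite{MP84}). Then
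$\sum_ia_iw_g\beta_g(a_i)^*$ is a unitary $\beta$-cocycle, and the corresponding perturbation of
$\beta$ is conjugate to $(\Ad w_g\circ\beta_g)|_{qBq}\otimes\id_\K$.

\end{document}
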